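\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\title{Correlations of long divisor sums and sparse cyclotomic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
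\begin{document}
\begin{abstract}
We evaluate the correlation of two divisor sums whose coefficients are arbitrary bounded weights on primes as large as $x^{1-\eps}$. From this we deduce, for every $0<\gamma<1/2$, an asymptotic formula for the number of binary cyclotomic polynomials $\Phi_{pq}$ with at most $(pq)^{1/2+\gamma}$ non-zero coefficients. The formula is due to Fouvry, and was previously known unconditionally only for $\gamma>9/20$. We also obtain a local law for the largest prime factors of consecutive integers.
\end{abstract}
\maketitle

\section{Introduction}
For a finitely supported sequence $\alpha=(\alpha_d)$, put
\[\lambda_\alpha(n):=\sum_{d\mid n}\alpha_d,\qquad \langle\alpha\rangle:=\sum_d\frac{\alpha_d}{d}.\]
If $\alpha$ and $\beta$ are bounded and supported on $[1,M]$ and $[1,N]$, the Chinese remainder theorem evaluates $\sum_{n\le x}\lambda_\alpha(n)\lambda_\beta(n+1)$ with an error $O(MN)$. One can go a little beyond $MN=x$ by using the bounds for Kloosterman fractions of Duke--Friedlander--Iwaniec \cite{DFI} and Bettin--Chandee \cite{BC}. We will need one such result.

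\begin{Proposition}[Proposition 2.1 of \cite{Wa}, with shift $1$]\label{prop:old}
Let $2\le z\le x$, and let $\alpha$ be real and supported on $[1,z]$, with $|\alpha_d|\le1$. Then
\[\sum_{n\le x}\lambda_\alpha(n)\lambda_\alpha(n+1)=x\sum_{(d_1,d_2)=1}\frac{\alpha_{d_1}\alpha_{d_2}}{d_1d_2}+O_\eps(x^{\frac{47}{74}+\eps}z^{\frac{53}{74}}).\]
\end{Proposition}

\noindent This has content for $z<x^{27/53-\eps}$. The underlying bounds have lately been sharpened \cite{DRZ,Pa}, but the savings remain small powers. Our main technical result treats divisors as large as $x^{1-\eps}$, when they are prime.

\begin{Proposition}\label{prop:main}
Let $\eps>0$, let $x$ be large, and suppose that $M,N\le x^{1-\eps}$ and $MN\ge x^{1+\eps}$. Let $\alpha$ and $\beta$ be complex sequences bounded by $1$, supported on the primes in $(M,2M]$ and $(N,2N]$ respectively. Then
\[\sum_{n\le x}\lambda_\alpha(n)\lambda_\beta(n+1)=\langle\alpha\rangle\langle\beta\rangle x+O_\eps\Big(\frac{x}{(\log x)^2(\log\log x)^{1/2}}\Big).\]
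\end{Proposition}

\noindent No equidistribution hypothesis is placed on $\alpha$ or $\beta$. When they are the indicator functions of dense sets of primes, the main term has order $x/(\log x)^2$.

The proof uses the invariance of $\lambda_\alpha$ and $\lambda_\beta$ under multiplication by small primes. This way of studying correlations goes back to Tao \cite{Ta}, and was recast in terms of traces by Helfgott--Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pi}. It has recently led to the two-point Chowla conjecture \cite{OA2}. We take our overall strategy from OpenAI's work on weighted dilation graphs \cite{OA1}, as described and applied by Walsh \cite{Wal} (see also \cite{HLWW,Li}). That is, we pass to integers with unusually many small prime factors, release some of those primes from their divisibility conditions, and finish with the circle method. We do not quote any estimates from these papers. In place of a count of closed walks we give a short argument with functions of low degree on a product space (Lemmas \ref{lem:influence} and \ref{lem:transfer}), and the remaining inputs are classical.\\

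Our first application, and the principal one, concerns the number $\vartheta(m)$ of non-zero coefficients of the cyclotomic polynomial $\Phi_m$. The first interesting case is that of \emph{binary} $m$, meaning $m=pq$ with $p$ and $q$ distinct primes. Here Carlitz \cite{Ca} proved that
\begin{equation}\label{eq:carlitz}
\vartheta(pq)=2\,\overline p\,\overline q-1,
\end{equation}
where $\overline p\in[1,q)$ is the inverse of $p$ modulo $q$, and $\overline q\in[1,p)$ is the inverse of $q$ modulo $p$. It follows that $m^{1/2}\ll\vartheta(m)\ll m$. Lenstra \cite{Le} showed that $\vartheta(m)<m^{8/13+\eps}$ for infinitely many binary $m$, and Bzd\k{e}ga \cite{Bz} gave upper and lower bounds for
\[H_\gamma(x):=\#\{m\le x:\ m\text{ binary},\ \vartheta(m)\le m^{1/2+\gamma}\}.\]
The expected size of this function was found by Fouvry \cite{Fo}, who derived the following statement from the Elliott--Halberstam conjecture.

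\begin{Conjecture}[Fouvry's asymptotic]\label{conj}
For each fixed $\gamma\in(0,1/2)$, as $x\to\infty$,
\[H_\gamma(x)\sim C(\gamma)\frac{x^{1/2+\gamma}}{\log x},\qquad\text{where }\ C(\gamma):=\frac{2}{1+2\gamma}\log\frac{1+2\gamma}{1-2\gamma}.\]
\end{Conjecture}

\noindent Fouvry proved this unconditionally for $12/25<\gamma<1/2$, using Kloosterman sums over primes. Shparlinski--Wijaya \cite{SW} reached $9/20<\gamma<1/2$ by bringing in the bounds of \cite{DFI}, and we know of no later improvement. We are able to treat the whole range.

\begin{Theorem}[Sparse binary cyclotomic polynomials]\label{thm:main}
Conjecture \ref{conj} is true for every $\gamma\in(0,1/2)$.
\end{Theorem}

Our second application is to the largest prime factor $P^+(n)$. Erd\H{o}s--Pomerance \cite{EP} showed that $P^+(n)$ and $P^+(n+1)$ are seldom close together. Above $x^{1/2}$, we can say how often they fall in the same dyadic interval.

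\begin{Theorem}\label{thm:largest}
Let $x^{1/2}\le M\le x^{1-\eps}$, and let $\mathcal A$ be any set of primes in $(M,2M]$. Then
\[\#\{n\le x:\ P^+(n),P^+(n+1)\in\mathcal A\}=x\Big(\sum_{p\in\mathcal A}\frac1p\Big)^2+O_\eps\Big(\frac{x}{(\log x)^2(\log\log x)^{1/2}}\Big).\]
\end{Theorem}

Proposition \ref{prop:main} is proved in Sections \ref{sec:reduce}--\ref{sec:short}, and the two theorems in Section \ref{sec:apps}. Throughout, $x$ is large, implied constants may depend on $\eps$, and $e(y):=e^{2\pi iy}$. A quantity is \emph{negligible} if it is $O_A((\log x)^{-A})$ for every $A$.

\section{Proof of Proposition \ref{prop:main}}\label{sec:reduce}

Put $P_1=\exp((\log x)^{1/20})$ and $P_2=\exp((\log x)^{1/10})$. Let $\cP$ be the set of primes in $(P_1,P_2]$, and let $\cQ$ be the set of primes $p$ with $(\log x)^{1/60}<\log p\le(\log x)^{1/30}$. The sums
\[\ell:=\sum_{p\in\cP}\frac1p,\qquad \ell':=\sum_{p\in\cQ}\frac1p\]
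are asymptotic to $\frac1{20}\log\log x$ and $\frac1{60}\log\log x$. Write
\[\cP(u):=\{p\in\cP:p\mid u\},\qquad \rho(u):=\frac1{\ell'}\#\{p\in\cQ:p\mid u\}.\]
On integers with a typical number of factors from $\cP$, we can save any power of $\log x$.

\begin{Proposition}\label{prop:typical}
Let $\alpha$ be bounded by $1$ and supported on primes in $[x^\eps,x^{1-\eps}]$, and put
\[F(u):=\rho(u)(\lambda_\alpha(u)-\langle\alpha\rangle).\]
Let $G:\mathbb N\to\mathbb C$ satisfy $G(pu)=G(u)$ for all $p\in\cP$, and $|G(u)|\le\log x$ for $u\le x^2$. Then, for all integers $K_1,K_2\in[\ell/2,2\ell]$ and all $A>0$,
\[S:=\sum_{\substack{u\le x\\|\cP(u)|=K_1,\ |\cP(u+1)|=K_2}}F(u)G(u+1)\ll_A\frac{x}{(\log x)^A}.\]
\end{Proposition}

\noindent Note that $F$ also has the two properties required of $G$. The atypical integers will be handled by the sieve.

\begin{Lemma}\label{lem:sieve}
Let $y\ge2$, $M,N\le2y$ and $MN\ge y^{1+\eps}$. For $1\le k\le y/M$ and $1\le l\le2y/N$, the number of pairs of primes $p\in(M,2M]$, $q\in(N,2N]$ with $lq-kp=1$ is
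\[\ll\frac{\sqrt{MN}}{(\log y)^2}\cdot\frac{\sqrt{kl}}{\varphi(k)\varphi(l)}.\]
In particular, there are $O(y/(\log y)^2)$ triples $(p,q,u)$ with $p,q$ in these ranges, $1\le u\le y$, $p\mid u$ and $q\mid u+1$.
\end{Lemma}
\begin{proof}
We may assume that $(k,l)=1$. The integer solutions are $p=p_0+lj$, $q=q_0+kj$, with $j$ confined to an interval of length $\min(M/l,N/k)$. This length lies between $y^\eps/2$ and $\sqrt{MN/kl}$. Also $M,N\ge y^\eps/2$. Each prime below $y^{\eps/4}$ therefore excludes two classes of $j$, or one class if it divides $kl$, and the upper-bound sieve gives the first claim. For the second, use $\sum_{k\le K}\sqrt k/\varphi(k)\ll\sqrt K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} assuming Proposition \ref{prop:typical}]
The hypotheses force $M,N\ge x^{2\eps}$. Apply Proposition \ref{prop:typical} with $\eps/2$ in place of $\eps$ and $G=\lambda_\beta$, and sum over $K_1$ and $K_2$. With
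\[\chi(u):=|\rho(u)-1|+\big|\,|\cP(u)|/\ell-1\big|,\]
we obtain
\begin{multline}\label{eq:remove}
\sum_{u\le x}(\lambda_\alpha(u)-\langle\alpha\rangle)\lambda_\beta(u+1)\\
\ll\frac{x}{(\log x)^3}+\sum_{u\le x}(\chi(u)+\chi(u+1))\Big(|\lambda_\alpha(u)|+\frac1{\log x}\Big)|\lambda_\beta(u+1)|.
\end{multline}
By Tur\'an's variance calculation, $\chi^2$ has mean $O(1/\log\log x)$ on any progression with at least $x^{\eps/2}$ terms whose modulus has no factor in $\cP\cup\cQ$. Applying this modulo each prime $q\in(N,2N]$ shows that the term $1/\log x$ makes an acceptable contribution to \eqref{eq:remove}. Together with Cauchy--Schwarz on dyadic ranges, it also gives
\[\sum_{k\le K}\chi(k)\frac{\sqrt k}{\varphi(k)}\ll\Big(\frac{K}{\log\log x}\Big)^{1/2}\qquad(x^\eps\le K\le x).\]
In the rest of \eqref{eq:remove} we write $u=kp$ and $u+1=lq$, so that $\chi(u)=\chi(k)$ and $\chi(u+1)=\chi(l)$. By Lemma \ref{lem:sieve}, this part is $O(x(\log x)^{-2}(\log\log x)^{-1/2})$. Since $\sum_{u\le x}\lambda_\beta(u+1)=\langle\beta\rangle x+O(N)$, the proposition follows.
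\end{proof}

\section{Proof of Proposition \ref{prop:typical}}\label{sec:graph}

We will multiply $u$ and $u+1$ by a product of $2L$ primes from $\cP$, and compare the resulting sum with sums in which the shift is averaged. The comparison is made first in a model where the primes are independent variables, then for random residue classes, and finally for the integers. Set
\[L:=\lfloor\ell^2\rfloor,\quad Z:=\exp(\ell^3),\quad H:=\lceil P_2^{10L}\rceil,\quad R:=\lfloor(\log x)^{1/2}\rfloor,\]
\[J_i:=2L+K_i,\quad \delta_i:=\ell^{J_i}/J_i!,\quad \delta:=\sqrt{\delta_1\delta_2}.\]
Thus $1/Z$ is negligible, the quantities $J_i!$, $4^L$ and $1/\delta$ are $Z^{o(1)}$, and $Z=P_1^{o(1)}$.

Let $\Delta(y):=\max(1-|y|,0)$. We use the cut-off
\[\psi(d):=\Delta\Big(\frac{d/D-1}{\eta}\Big),\]
where $1\le D\le P_2^{2L}$ and $1/Z\le\eta\le1/10$ will be chosen at the end. Until then, all estimates are uniform in $D$ and $\eta$.

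A bold letter such as $\bd$ denotes a tuple of primes from $\cP$, and the plain letter $d$ denotes their product. Expectations over tuples are taken with independent entries, each equal to $p$ with probability $1/(p\ell)$. A \emph{kernel of order $j$} is a function $h(\bd,\ba,\bb,t)$ of $\bd\in\cP^j$, $\ba\in\cP^{J_1-j}$, $\bb\in\cP^{J_2-j}$ and $t\in\mathbb Z$. We need the following kernels.

The first is $h_0:=\psi(d)1_{t=1}$, of order $2L$. The others are indexed by pairs $\bi=(i_1,i_2)$ with $1\le i_1,i_2\le L$, and have order $2L-i_1-i_2$. Put $Y=D/d$ and $W=\lfloor Y/Z^2\rfloor$, and let
\[\kappa_d(t):=\frac1W\Delta\Big(\frac tW\Big)\sum_{q\le Z}\ \sum_{\substack{s\bmod q\\(s,q)=1}}e\Big(-\frac{st}q\Big),\qquad h_\bi:=\psi(dc_1c_2)\,\kappa_d(t-c_1c_2).\]
Here $c_1$ is the product of the first $i_1$ entries of $\ba$, and $c_2$ is the product of the first $i_2$ entries of $\bb$. The factor $\psi$ vanishes unless $Y\ge P_1^2/2$, so we consider only such $d$, and then $W\ge P_1$. Each kernel satisfies $|h|\le\nu_d(t)$, where
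\[\nu_d(t):=1_{t=1}\ \text{ for }h_0,\qquad \nu_d(t):=2Z^4Y^{-1}1_{1\le t\le2Y}\ \text{ for }h_\bi.\]
Finally, let $\mathfrak c_\bi:=(-1)^{i_1+i_2}\binom L{i_1}\binom L{i_2}$, so that $\sum_\bi|\mathfrak c_\bi|\le4^L$.\\

We begin with the model. For finitely supported $f:\mathbb Z\times\cP^{J_1}\to\mathbb C$ and $g:\mathbb Z\times\cP^{J_2}\to\mathbb C$, write $\|f\|^2=\sum_u\E|f(u,\cdot)|^2$ and
\[\cB_h(f,g):=\sum_{u,t}\E_{\bd,\ba,\bb}\,h(\bd,\ba,\bb,t)f(u,\bd,\ba)g(u+dt,\bd,\bb).\]

\begin{Lemma}\label{lem:model}
If $f$ and $g$ are symmetric in their prime variables, then for every $A$
\[\cB_{h_0}(f,g)-\sum_\bi\mathfrak c_\bi\cB_{h_\bi}(f,g)\ll_A(\log x)^{-A}\|f\|\|g\|.\]
\end{Lemma}
\begin{proof}
Let $E_i$ denote averaging over the $i$th prime variable. These are commuting orthogonal projections. Let $f_0$ and $g_0$ be obtained from $f$ and $g$ by applying every $E_i$ with $i>2L$, so that
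\begin{equation}\label{eq:B0}
\cB_{h_0}(f,g)=\sum_u\E_\bd\,\psi(d)f_0(u,\bd)g_0(u+d,\bd).
\end{equation}
Put $\Pi_1=\prod_{i\le L}(1-E_i)$ and $\Pi_2=\prod_{L<i\le2L}(1-E_i)$. Consider the $L+K_1$ indices outside $(L,2L]$. Applying $E_i$ at $K_1$ of these, and $1-E_i$ at the rest, produces $\binom{L+K_1}{K_1}$ mutually orthogonal components of $f$. By symmetry they have equal norms, and one of them is $\Pi_1f_0$. Hence
\[\|\Pi_1f_0\|^2\le\binom{L+K_1}{K_1}^{-1}\|f\|^2\le(3/\ell)^{\ell/2}\|f\|^2,\]
and the factor $(3/\ell)^{\ell/2}$ is negligible. The same holds for $\Pi_2g_0$. So in \eqref{eq:B0} we may replace $f_0$ by $(1-\Pi_1)f_0$ and $g_0$ by $(1-\Pi_2)g_0$.

Expand $1-\Pi_1$ and $1-\Pi_2$. In a typical term, $i_2\ge1$ of the variables have been averaged out of $f_0$, and $i_1\ge1$ different variables have been averaged out of $g_0$. By symmetry, the total is $\sum_\bi\mathfrak c_\bi\cB_{h'_\bi}(f,g)$, where $h_\bi':=\psi(dc_1c_2)1_{t=c_1c_2}$.

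It remains to compare $h'_\bi$ with $h_\bi$. Let $\hat f=\sum_uf(u,\cdot)e(u\theta)$, $\hat g=\sum_vg(v,\cdot)e(-v\theta)$ and $\hat\kappa_d(\phi)=\sum_t\kappa_d(t)e(t\phi)$. Then
\[\cB_{h'_\bi}(f,g)-\cB_{h_\bi}(f,g)=\int_0^1\E_\bd\,(1-\hat\kappa_d(d\theta))\,\E_{\ba,\bb}\,\psi(dc_1c_2)e(d\theta c_1c_2)\hat f(\theta,\bd,\ba)\hat g(\theta,\bd,\bb)\,d\theta.\]
By Cauchy--Schwarz and Parseval, it is enough to show that for fixed $\theta$ and $\bd$ the integrand is $\ll Z^{-1/3}(\E_\ba|\hat f|^2)^{1/2}(\E_\bb|\hat g|^2)^{1/2}$.

Put $\phi=d\theta$, and choose a reduced fraction $s/q$ with $q\le Y/Z$ and $|\phi-s/q|\le Z/(qY)$. Now $\hat\kappa_d$ is a sum of translates of the kernel $(\sin(\pi W\phi)/(W\sin\pi\phi))^2$, whose centres are $Z^{-2}$-separated. Thus $\hat\kappa_d(\phi)\ll1$ always. If $q\le Z$ then $\hat\kappa_d(\phi)=1+O(Z^{-2})$, and we are done.

Suppose that $q>Z$. The variable $c_1$ takes any given value $c$ with probability at most $L!/c$, and likewise for $c_2$. So the inner expectation has the form
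\[\sum_{c_1,c_2}\frac{y_{c_1}z_{c_2}}{\sqrt{c_1c_2}}\psi(dc_1c_2)e(\phi c_1c_2),\qquad \|y\|_2^2\le L!\,\E_\ba|\hat f|^2,\quad\|z\|_2^2\le L!\,\E_\bb|\hat g|^2.\]
Split into dyadic ranges $c_i\asymp C_i$, where $C_i\ge P_1$ and $C_1C_2\asymp Y$. Since $\psi$ has bounded variation, Vinogradov's bilinear estimate \cite[Section 13.4]{IK} bounds each piece by
\[\ll\|y\|_2\|z\|_2\Big(\frac1q+\frac1{C_1}+\frac1{C_2}+\frac qY\Big)^{1/2}\log x\ll Z^{-1/2}\|y\|_2\|z\|_2\log x.\]
There are $O(\log x)$ pieces, and the lemma follows.
\end{proof}

Next we introduce divisibility. Give $\Omega:=\prod_{p\in\cP}\mathbb Z/p\mathbb Z$ the uniform measure, and for $\omega\in\Omega$ put
\[\cP(u,\omega):=\{p\in\cP:\omega_p\equiv u\ (\mathrm{mod}\ p)\}.\]
Thus $\cP(u,0)=\cP(u)$. We write $\omega[\bd\to u]$ for the result of resetting $\omega_p$ to $u$ for each $p$ in $\bd$. A tuple \emph{lists} a set if it enumerates that set without repetition, in some order. For a kernel of order $j$, define
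\[\cM_h(u,v;\omega):=\delta\,\ell^{\,j-J_1-J_2}\sum_{\bd,\ba,\bb}h\Big(\bd,\ba,\bb,\frac{v-u}d\Big),\]
where $\bd$, $\ba$ and $\bb$ list the sets $\cP(u,\omega)\cap\cP(v,\omega)$, $\cP(u,\omega)\setminus\cP(v,\omega)$ and $\cP(v,\omega)\setminus\cP(u,\omega)$. This vanishes unless $|\cP(u,\omega)|=J_1$, $|\cP(v,\omega)|=J_2$ and $|v-u|\le H$. Even with $\nu_d(t)$ in place of $h$,
\begin{equation}\label{eq:schur}
\text{each row and column of }\cM_h\text{ has absolute sum at most }4Z^4J_1!J_2!\le Z^5.
\end{equation}

Let $K\in\{K_1,K_2\}$. Call a set $\mathcal S\subset\cP$ of size $2L+K$ \emph{good} if, for each $p\in\cP\setminus\mathcal S$, at most $4^K$ of the $K$-element subsets of $\mathcal S$ have their product in any one class modulo $p$.

\begin{Lemma}\label{lem:good}
A random tuple in $\cP^{2L+K}$ lists a set which is not good with probability at most $P_1^{-1/2}$.
\end{Lemma}
\begin{proof}
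For such a tuple there are index sets $I_1\ne I_2$ and $I_3\not\subset I_1\cup I_2$, all of size $K$, whose products are congruent modulo some $p\in\cP$ outside the tuple. There are $Z^{o(1)}$ choices for the index sets. Fix $i\in I_3\setminus(I_1\cup I_2)$, and condition on all entries but the $i$th. The prime $p$ divides the non-zero difference of the first two products, so there are at most $\log x$ choices for it. For each choice, the $i$th entry must lie in a single class modulo $p$, which has probability $O(P_1^{-1}\log x)$.
\end{proof}

Let $\cT(u,v;\omega)$ equal $(\cM_{h_0}-\sum_\bi\mathfrak c_\bi\cM_{h_\bi})(u,v;\omega)$ if $\cP(u,\omega)$ and $\cP(v,\omega)$ are both good, and $0$ otherwise. For finitely supported $\Psi:\mathbb Z\times\Omega\to\mathbb C$, put
\[V_p(u,\omega):=\frac1p\sum_{z\bmod p}|\Psi(u,\omega)-\Psi(u,\omega[p\to z])|^2,\]
\[\|\Psi\|^2:=\sum_u\E_\omega|\Psi(u,\omega)|^2,\qquad\|\Psi\|_*^2:=\|\Psi\|^2+\sum_{p\in\cP}\sum_u\E_\omega V_p(u,\omega).\]
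The next lemma is the heart of the argument. The idea is that $u$ has so many potential neighbours that the primes attached to a typical one have little influence on $\Psi(u,\omega)$.

\begin{Lemma}\label{lem:influence}
For all finitely supported $\Psi$ and $\Phi$, and every $A$,
\[\sum_{u,v}\E_\omega\cT(u,v;\omega)\Psi(u,\omega)\Phi(v,\omega)\ll_A(\log x)^{-A}\|\Psi\|_*\|\Phi\|_*.\]
\end{Lemma}
\begin{proof}
For $\mathbf n\in\cP^{J_1}$, let $f_\omega(u,\mathbf n):=\Psi(u,\omega[\mathbf n\to u])$ if $\mathbf n$ lists a good set and $\cP(u,\omega)=\emptyset$, and let $f_\omega(u,\mathbf n):=0$ otherwise. Define $g_\omega$ from $\Phi$ in the same way, with $J_2$ for $J_1$. These functions are symmetric. The point $\omega[\mathbf n\to u]$ is uniform on an event of probability $1/n$, so
\[\E_\omega|f_\omega(u,\mathbf n)|^2\le n\,\E_\omega|\Psi(u,\omega)|^21_{\mathbf n\text{ lists }\cP(u,\omega)}.\]
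Averaging over $\mathbf n$ gives
\begin{equation}\label{eq:norms}
\delta_1\E_\omega\|f_\omega\|^2\le\|\Psi\|^2,\qquad\delta_2\E_\omega\|g_\omega\|^2\le\|\Phi\|^2.
\end{equation}
Let $\Sigma_h$ be the sum in the lemma with $\cM_h$ in place of $\cT$, still restricted to good sets. By Lemma \ref{lem:model} and \eqref{eq:norms}, it suffices to prove that
\begin{equation}\label{eq:claim}
|\Sigma_h-\delta\,\E_\omega\cB_h(f_\omega,g_\omega)|\le\eps_h\|\Psi\|_*\|\Phi\|_*,
\end{equation}
with $\eps_{h_0}$ negligible and $\eps_{h_\bi}\le P_1^{-1/3}$.

Write $v=u+dt$. Call $(\bd,\ba,\bb,t)$ \emph{admissible} if $(\bd,\ba)$ and $(\bd,\bb)$ list good sets and $\gcd(a,b)=\gcd(ab,t)=1$. Only admissible tuples occur in $\Sigma_h$. For these, put $\omega^*=\omega[\bd,\ba\to u][\bb\to v]$. Conditioning on the coordinates at the primes dividing $dab$, we find that
\begin{equation}\label{eq:real}
\Sigma_h=\delta\sum_{u,t}\E_{\bd,\ba,\bb,\omega}\,h\,1_{\mathcal E'}\,\Psi(u,\omega^*)\Phi(v,\omega^*).
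\end{equation}
Here $\mathcal E'$ is the event that the tuple is admissible and that every prime in $\cP(u,\omega)\cup\cP(v,\omega)$ divides $dab$.

Let $\mathcal E$ be the event that the tuple is admissible and $\cP(u,\omega)=\cP(v,\omega)=\emptyset$. The integrand in \eqref{eq:real} does not depend on $\omega_p$ for $p\mid dab$. Replacing $\mathcal E'$ by $\mathcal E$ therefore multiplies the contribution of each tuple by $1+O(L/P_1)$. By \eqref{eq:schur} and Schur's test, this costs $O(Z^6P_1^{-1}\|\Psi\|\|\Phi\|)$.

We may also insert $1_{\mathcal E}$ into $\delta\E_\omega\cB_h(f_\omega,g_\omega)$. Indeed, a non-zero term outside $\mathcal E$ has $\gcd(a,b)>1$ or $\gcd(ab,t)>1$. For fixed $\bd$ and $\ba$, these terms have mass $O(L^2Z^4/P_1)$ with respect to $\sum_t\nu_d(t)\E_\bb$. By Cauchy--Schwarz and \eqref{eq:norms}, they contribute $O(Z^5P_1^{-1/2}\|\Psi\|\|\Phi\|)$.

It remains to replace $\Psi(u,\omega^*)$ by $f_\omega(u,\bd,\ba)$ on $\mathcal E$, and similarly for $\Phi$. Let $k$ be the length of $\bb$, let $\Gamma=\max_{1\le i\le k}(i-1)!\,\ell^{-i}$, and let
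\[\sigma:=\max_{\mathcal S,p,z}\ \frac1{J_1!}\sum_{(\bd,\ba)\text{ lists }\mathcal S}\ \sum_{t:\ dt\equiv z\ (\mathrm{mod}\ p)}\nu_d(t),\]
where $\mathcal S$ runs over good sets of size $J_1$, $p\in\cP\setminus\mathcal S$ and $z\in\mathbb Z$. We claim that
\begin{equation}\label{eq:replace}
\delta_1\sum_{u,t}\E_{\bd,\ba,\bb,\omega}\,\nu_d(t)1_{\mathcal E}\,|\Psi(u,\omega^*)-f_\omega(u,\bd,\ba)|^2\le k^2\Gamma\sigma\|\Psi\|_*^2.
\end{equation}

To see this, write $\bb=(b_1,\dots,b_k)$ and $\omega^{(i)}=\omega[\bd,\ba\to u][b_1,\dots,b_i\to v]$. On $\mathcal E$, the difference in \eqref{eq:replace} is the sum of the $k$ increments $\Psi(u,\omega^{(i)})-\Psi(u,\omega^{(i-1)})$. Also on $\mathcal E$, the point $\omega^{(i)}$ lies in
\[\Omega_i:=\{\omega':\ (\bd,\ba)\text{ lists }\cP(u,\omega'),\ \ (\bd,b_1,\dots,b_i)\text{ lists }\cP(v,\omega')\}.\]
Moreover $\omega^{(i-1)}$ is obtained from $\omega^{(i)}$ by resetting the coordinate at $b_i$ to an independent uniform value. So for each admissible tuple
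\[\E_\omega1_{\mathcal E}|\Psi(u,\omega^{(i)})-\Psi(u,\omega^{(i-1)})|^2\le dab_1\cdots b_i\,\E_{\omega'}1_{\Omega_i}(\omega')V_{b_i}(u,\omega').\]
When we average over the tuples, the factor $dab_1\cdots b_i$ cancels and leaves a sum over $\bd,\ba,b_1,\dots,b_i$ with weight $\ell^{-J_1-i}$. Fix $u$, $\omega'$ and $p=b_i$. Then $(\bd,\ba)$ lists the good set $\cP(u,\omega')$, which does not contain $p$, and $dt\equiv\omega'_p-u\pmod p$. Once $\bd$ and $t$ are chosen, $b_1,\dots,b_{i-1}$ are determined up to order. The total weight attached to $V_p(u,\omega')$ is therefore at most
\[\delta_1\ell^{-J_1-i}J_1!\,\sigma\,(i-1)!\le\Gamma\sigma.\]
Cauchy--Schwarz over the $k$ increments now gives \eqref{eq:replace}. The same argument applies to $\Phi$, with the two endpoints exchanged.

For $h_0$ we have $k=K_2$ and $\Gamma\le2^{2\ell}\le\log x$. The class of $d$ modulo $p$ determines that of $a$, so goodness gives
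\[\sigma\le4^{K_1}\binom{J_1}{K_1}^{-1}\le(5/\ell)^{\ell/2}.\]
Thus $k^2\Gamma\sigma$ is negligible, while $\sum_t\nu_d(t)=1$. For $h_\bi$, the sum over $t$ alone gives $\sigma\ll Z^4/P_1$, while $k^2\Gamma\le Z$ and $\sum_t\nu_d(t)\le4Z^4$. In both cases, \eqref{eq:claim} follows from \eqref{eq:norms}, \eqref{eq:replace} and Cauchy--Schwarz.
\end{proof}

We now return to the integers. Put $X=xD$ and
\[\cM_h[F_1,G_1]:=\sum_{u,v}\cM_h(u,v;0)F_1(u)G_1(v).\]

\begin{Lemma}\label{lem:transfer}
If $F_1$ and $G_1$ are supported on $[1,2X]$ and bounded by $\log x$, then for every $A$
\[\cM_{h_0}[F_1,G_1]-\sum_\bi\mathfrak c_\bi\cM_{h_\bi}[F_1,G_1]\ll_A\delta X(\log x)^{-A}.\]
\end{Lemma}
\begin{proof}
Let $I=[1,H^2]\cap\mathbb Z$, and let $\cT_\omega$ be the matrix $(\cT(u,v;\omega))_{u,v\in I}$. Put $r=\lceil\log H\rceil$ and $\xi=(\log x)^{-A-2}$. Each entry of a product of at most $2r$ matrices $\cT_\omega$ or $\cT_\omega^*$ is a linear combination of indicators of events
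\[\mathcal F=\{\omega:\ \cP(u_i,\omega)=\mathcal S_i\text{ for all }i\},\]
involving at most $2r+1$ points $u_i$, with $|\mathcal S_i|\le3L$. Summed over all entries, the coefficients have total modulus $H^{O(r)}\le\exp((\log x)^{1/4})$.

Say that a function on $\Omega$ has \emph{degree} at most $k$ if it is a sum of functions each depending on at most $k$ coordinates. We have $1_{\mathcal F}=1_{\mathcal F'}1_{n(\omega)=0}$, where $\mathcal F'$ depends only on the coordinates in $\bigcup\mathcal S_i$, and $n(\omega)$ counts the other primes lying in some $\cP(u_i,\omega)$. By the Bonferroni inequalities,
\begin{equation}\label{eq:bonf}
\Big|1_{\mathcal F}-1_{\mathcal F'}\sum_{k<R}(-1)^k\binom{n(\omega)}k\Big|\le\binom{n(\omega)}R,
\end{equation}
and
\[\E_\omega\binom{n(\omega)}R^2\le e^{-2R}\,\E_\omega(1+e)^{2n(\omega)}\le e^{-2R+O(r\ell)}\le e^{-R}.\]
The approximant and the majorant in \eqref{eq:bonf} both have degree at most $2R$. We use this twice.

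First, fix $u_0\in I$, let $\Phi_0(u,\omega)=1_{u=u_0}$, and obtain $\Phi_1,\dots,\Phi_r$ by applying $\cT_\omega$ and $\cT_\omega^*$ alternately. Then $\Phi_k=\Phi'+\Phi''$, where each $\Phi'(u,\cdot)$ has degree at most $2R$ and $\|\Phi''\|\le e^{-R/3}$. Expanding in the characters of $\Omega$ shows that $\|\Phi'\|_*^2\le(1+4R)\|\Phi'\|^2$ and $\|\Phi''\|_*^2\le(1+2|\cP|)\|\Phi''\|^2$. (This is the usual bound for total influence in terms of degree; see \cite[Chapter 8]{OD}.) Hence
\[\|\Phi_k\|_*\le(\log x)\max(\|\Phi_k\|,e^{-R/4}).\]
We deduce by induction that $\|\Phi_k\|\le\xi^k$ for $k\le r$. Indeed $\xi^r\ge e^{-R/4}$, so if the bound held for $k$ and failed for $k+1$, Lemma \ref{lem:influence} would give
\[\|\Phi_{k+1}\|^2\le\xi(\log x)^{-2}\|\Phi_{k+1}\|_*\|\Phi_k\|_*\le\xi^{k+1}\|\Phi_{k+1}\|,\]
a contradiction. Summing over $u_0$, we get $\E_\omega\operatorname{tr}(\cT_\omega^*\cT_\omega)^r\le H^2\xi^{2r}$.

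Second, take $\omega$ to be the reduction of $-n$, where $n$ runs over the integers in $[-H^2,2X]$. The approximant and the majorant in \eqref{eq:bonf} are then combinations of indicators of residue classes, with coefficients of total modulus $P_2^{O(R)}=x^{o(1)}$. So $\mathcal F$ occurs with frequency $\mathbb P(\mathcal F)+O(e^{-R/2})$, and the mean of the trace over $n$ is at most $2H^2\xi^{2r}$. By Markov's inequality, the operator norm of $\cT_{-n}$ is at most $e^2\xi$ for all but $O(XH^{-2})$ values of $n$. For the exceptional values it is at most $Z^6$, by \eqref{eq:schur}.

Since $\cT(u,v;-n)=\cT(n+u,n+v;0)$, and this vanishes for $|u-v|>H$, we have
\[\sum_{u,v}\cT(u,v;0)F_1(u)G_1(v)=\frac1{H^2}\sum_n\sum_{u,v\in I}\cT(u,v;-n)F_1(n+u)G_1(n+v)+O\Big(\frac{XZ^7}H\Big).\]
We may restrict $F_1$ to integers with $|\cP(u)|=J_1$, of which there are at most $2\delta_1X$ in $[1,2X]$, and similarly for $G_1$. By Cauchy--Schwarz, the right-hand side is
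\[\ll\xi\delta X(\log x)^2+XZ^7/H\ll\delta X(\log x)^{-A}.\]
Finally, by Lemma \ref{lem:good} only $O(XP_1^{-1/2})$ of these integers fail to have $\cP(u)$ good. By \eqref{eq:schur}, restoring them costs $O(XZ^7P_1^{-1/2})$, which is acceptable.
\end{proof}

The last ingredient is the only one that uses the shape of $F$. It is proved in Section \ref{sec:short}.

\begin{Lemma}\label{lem:short}
Let $F$ be as in Proposition \ref{prop:typical}. Suppose that $x\le U\le x^2$, $P_1\le W\le H$, $1\le q\le Z$ and $s\in\mathbb Z$. Let $w(u)$ be bounded by $1$ and depend only on $\cP(u)$. Then, for every $B>0$,
\[\sum_{y\in\mathbb Z}\frac1W\Big|\sum_{u\le U}F(u)w(u)e\Big(\frac{su}q\Big)\Delta\Big(\frac{y-u}W\Big)\Big|\ll_BUZ^{-B}.\]
\end{Lemma}

\begin{proof}[Proof of Proposition \ref{prop:typical}]
Take $\eta=(\log x)^{-A-2}$. The entries of a random $\bd\in\cP^{2L}$ are distinct with probability $1-o(1)$. By the pigeonhole principle we may choose $D$ so that
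\[\E_\bd1_{\bd\text{ distinct}}\,\psi(d)\gg\eta/\log x.\]
Apply Lemma \ref{lem:transfer} with $F_1=F1_{[1,X]}$ and $G_1=G1_{[1,2X]}$. In each term both variables are multiples of $d$. We divide them by $d$, which does not change the values of $F$ and $G$.

For $h_0$ the variables become $u$ and $u+1$, with $u\le X/d=(1+O(\eta))x$. Only $O(xL/P_1)$ values of $u$ have $\gcd(u(u+1),d)>1$. Therefore
\[\cM_{h_0}[F_1,G_1]=\delta\,\frac{K_1!K_2!}{\ell^{K_1+K_2}}\,\E_\bd1_{\bd\text{ distinct}}\,\psi(d)\,d\,\big(S+O(\eta x(\log x)^2)\big).\]
The fraction here is at least $e^{-2\ell}\ge1/\log x$. So it is enough to prove that $\cM_{h_\bi}[F_1,G_1]\ll\delta X/Z$ for each $\bi$, and then to use Lemma \ref{lem:transfer} with $2A+4$ in place of $A$.

We have $|\cM_{h_\bi}[F_1,G_1]|\le\delta\,\E_\bd\,d\,|\Sigma_\bd|$, where
\[\Sigma_\bd:=\sum_{u\le xY}\sum_vF(u)G(v)\sum_{\ba,\bb}\psi(dc_1c_2)\kappa_d(v-u-c_1c_2).\]
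Here $\ba$ and $\bb$ list the primes of $\cP(u)$ and $\cP(v)$ that do not divide $d$, and $\gcd(a,b)=1$. Our goal is $\Sigma_\bd\ll xY/Z$. A common prime of $a$ and $b$ divides $v-u$, so the condition $\gcd(a,b)=1$ can be dropped at a cost of $O(xYZ^5/P_1)$.

Separate the fractions $s/q$ in $\kappa_d$, of which there are at most $Z^2$. Split each of $c_1$ and $c_2$ into at most $Z^{12}$ cells, a cell being a class modulo $q$ within an interval $(C,(1+Z^{-10})C]$. On each pair of cells, replace $c_1c_2$ by one of its values $z$. This leaves the exponential unchanged. It alters $\psi(dc_1c_2)\Delta((v-u-c_1c_2)/W)$ by $O(Z^{-8})$, and only when $|v-u|\le3Y$. The total error is $O(xYZ^{-3})$.

The sums over $\ba$ and $\bb$ have now become weights of size $Z^{o(1)}$, depending only on $\cP(u)$ and $\cP(v)$ respectively. Putting $y=v-z$, we bound what remains by $Z^{27}$ times a sum of the kind in Lemma \ref{lem:short}, with $U=xY$. Taking $B=28$ completes the proof.
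\end{proof}

\section{Proof of Lemma \ref{lem:short}}\label{sec:short}

We use a simple case of the method of Matom\"aki--Radziwi\l\l\ \cite{MR}. Put $Z_1=Z^{B+3}$ and $T=UZ_1/W$. For a finitely supported function $f$ on $\mathbb N$, define
\[\|f\|_T:=T\int_0^\infty\Big|\sum_uf(u)\Delta\Big(T\log\frac uz\Big)\Big|\frac{dz}z\le\sum_u|f(u)|.\]
For $u\le U$ we have
\[\Delta\Big(\frac{y-u}W\Big)=T\int_0^\infty\Delta\Big(T\log\frac uz\Big)\Delta\Big(\frac{y-z}W\Big)\frac{dz}z+O(Z_1^{-1}1_{|y-u|\le2W}).\]
So it suffices to show that $\|f\|_T\ll UZ^{-B}$ for $f(u)=F(u)w(u)e(su/q)1_{u\le U}$.

Let $F_0=\lambda_\alpha-\langle\alpha\rangle$, which is $O(1)$ on $[1,x^2]$. Both $F_0$ and $w$ are invariant under multiplication by primes of $\cQ$, so
\[f(u)=\frac1{\ell'}\sum_{\substack{pv=u\le U\\p\in\cQ}}F_0(v)w(v)e(spv/q).\]
Split $\cQ$ into at most $Z_1^2$ sets $\cQ'$, each lying in one class modulo $q$ and in one interval $(Q,(1+1/Z_1)Q]$. Replace the condition $pv\le U$ by $v\le V:=U/Q$. In total this changes $f$ by $O(UZ_1^{-1}\log x)$ in $\ell^1$.

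By M\"obius inversion $w(v)=\sum_{k\mid v}w_k$, where $k$ runs over squarefree products of primes from $\cP$ and $|w_k|\le2^{|\cP(k)|}$. Let $w'$ be the part with $|\cP(k)|\le R$, in which $k=x^{o(1)}$. Then
\[\sum_{v\le V}|w(v)-w'(v)|^2\le2^{-R}\sum_{v\le V}18^{|\cP(v)|}\le2^{-R}e^{17\ell}V,\]
so we may replace $w$ by $w'$. It is now enough to prove that $\|1_{\cQ'}*g\|_T\ll UZ_1^{-3}$, where $g(v)=F_0(v)w'(v)e(s'v/q)1_{v\le V}$ for some integer $s'$.

Let $D_1(t)=\sum_{p\in\cQ'}p^{-it}$ and $D_2(t)=\sum_vg(v)v^{-it}$. By Cauchy--Schwarz and Plancherel,
\begin{equation}\label{eq:plancherel}
\|1_{\cQ'}*g\|_T^2\ll\log x\int_{\mathbb R}|D_1(t)D_2(t)|^2\min(1,T/|t|)^4\,dt.
\end{equation}
The range $|t|>x^6$ is trivially acceptable. We have $T\le V$ and $\sum|g(v)|^2\ll V$. By the mean value theorem \cite[Theorem 9.1]{IK}, those $t$ with $|D_1(t)|\le QZ_1^{-4}$ contribute $O(U^2Z_1^{-8})$ to the integral, which is also acceptable.

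Now apply the mean value theorem to $D_1^j$, with $j=\lceil6\log x/\log Q\rceil\ll(\log x)^{59/60}$. It shows that the remaining $t\in[-x^6,x^6]$ form a set of measure $\ll2^jj!\,Z_1^{8j}=x^{o(1)}$. Thus we need only show that, for some $c=c(\eps)>0$,
\begin{equation}\label{eq:D2}
D_2(t)\ll Vx^{-c}\qquad(|t|\le x^6).
\end{equation}

If $n\le x^{1-2\eps/3}$ and $(n,q)=1$, then for every $z$ and $|t|\le x^6$ we have
\[\sum_{\substack{v\le V,\ n\mid v\\v\equiv z\ (\mathrm{mod}\ q)}}v^{-it}=\frac{V^{1-it}}{nq(1-it)}+O\Big(\frac Vnx^{-2c}\Big).\]
Indeed, after removing a factor $(nq)^{-it}$ this is a sum of $(i_0+\theta)^{-it}$ over integers $i_0\ge0$, with $0<\theta\le1$, of length $V'=V/(nq)\ge x^{\eps/2}$. Euler summation handles $|t|\le\sqrt{V'}$, and van der Corput's estimates \cite[Chapter 8]{IK} handle the rest.

Write $F_0(v)=\sum_m\alpha_m(1_{m\mid v}-1/m)$, expand $w'$, and split $v$ into classes modulo $q$. The integers $q$, $k$ and $m$ are pairwise coprime, so we can apply the formula with $n=km$ and with $n=k$. The main terms cancel. As $\sum_k|w_k|/k\le e^{2\ell}$ and $\sum_m|\alpha_m|/m\ll1$, we obtain \eqref{eq:D2}. \qed

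\section{Proof of applications}\label{sec:apps}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\tau=1/2+\gamma$. Implied constants may now depend on $\gamma$. In the notation of \eqref{eq:carlitz} we have $p\overline p+q\overline q=pq+1$. Order the two primes so that $q\overline q\le p\overline p$, and let $u=q\overline q-1$. Then $p\mid u$, $q\mid u+1$, $1\le u<pq/2$, and
\[\vartheta(pq)+1=2(u+1)\Big(1-\frac u{pq}\Big).\]
For $1/4\le c\le1$, let $\mathcal R(c)$ count the triples $(p,q,u)$ with
\[pq\le x,\qquad1\le u\le c(pq)^\tau,\qquad p\mid u,\qquad q\mid u+1.\]
Each large binary integer comes from at most one such triple, namely the one just described. So for fixed $c_-<1/2<c_+$,
\[\mathcal R(c_-)-O_{c_-}(1)\le H_\gamma(x)\le\mathcal R(c_+)+O_{c_+}(1).\]
It therefore suffices to show that $\mathcal R(c)\sim2c\,C(\gamma)x^\tau/\log x$.

Fix a small $\xi>0$. Since $\tau<1$, Lemma \ref{lem:sieve} shows that a dyadic box with $pq\asymp x'$ contains $O((x')^\tau/(\log x')^2)$ triples. For each dyadic $x'$ there are $O(\log x')$ such boxes. Hence the triples with $pq\le\xi x$ number $O(\xi^\tau x^\tau/\log x)$ for large $x$. Every triple has $\max(p,q)\le x^\tau+1$, so in the same way those with $\max(p,q)>x^{\tau-\xi}$ number $O(\xi x^\tau/\log x)$.

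Cover the remaining pairs $(p,q)$ by $O_\xi(\log x)$ disjoint boxes $(M,(1+\xi)M]\times(N,(1+\xi)N]$. In each box, apply Proposition \ref{prop:main} to the indicator functions of the primes, with $x$ replaced by $c(MN)^\tau$ and by $c((1+\xi)^2MN)^\tau$. The hypotheses hold for some $\eps=\eps(\xi,\gamma)>0$, and the error terms add up to $o(x^\tau/\log x)$. The boxes that meet the curve $pq=x$ have main terms totalling $O(\xi x^\tau/\log x)$. The discarded ranges can be restored to the main term by Chebyshev's bound. Letting $x\to\infty$ and then $\xi\to0$, we conclude that
\[\mathcal R(c)=c\sum_{\substack{pq\le x\\p,q\le x^\tau}}(pq)^{\tau-1}+o\Big(\frac{x^\tau}{\log x}\Big).\]
The terms with $p<x^{1-\tau}$ contribute $O(x^\tau/(\log x)^2)$. By the prime number theorem, the rest of the sum is asymptotic to
\[\frac{x^\tau}\tau\sum_{x^{1-\tau}\le p\le x^\tau}\frac1{p\log(x/p)}\sim\frac{x^\tau}{\tau\log x}\int_{1-\tau}^\tau\frac{ds}{s(1-s)}=\frac{2x^\tau}{\tau\log x}\log\frac\tau{1-\tau}.\]
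This equals $2C(\gamma)x^\tau/\log x$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:largest}]
Let $\alpha=1_{\mathcal A}$. For $n\le x+1$, the function $\lambda_\alpha(n)$ is the indicator of $P^+(n)\in\mathcal A$. If $M\ge x^{0.505}$, apply Proposition \ref{prop:main}. Otherwise apply Proposition \ref{prop:old} with $z=2M$. Its error term is $O(x^{0.998})$, and removing the condition $(d_1,d_2)=1$ changes its main term by $O(x^{1/2})$.
\end{proof}

\section{Comparison with the Kloosterman fraction method}

Proposition \ref{prop:main} covers a much wider range than Proposition \ref{prop:old}, but its error term is far weaker. The loss occurs in \eqref{eq:remove}. Our argument finds cancellation only when the cofactors of the two large primes have a supply of small prime factors, whereas bounds for Kloosterman fractions need no such structure and save a power of $x$.

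For the same reason, Theorem \ref{thm:main} concerns fixed $\gamma$ only. The very sparsest binary cyclotomic polynomials, those with $\vartheta(pq)\ll(pq)^{1/2}$, come from solutions of $lq-kp=1$ with $k$ and $l$ bounded. Counting these asymptotically is a case of the Hardy--Littlewood prime pair conjecture, about which the present method says nothing.

\end{document}
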